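\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\parskip \medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BM}{\mathbf{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Return probabilities and an invariance principle\\
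for balanced excited random walks in $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the walk in $\Z^3$ that leaves a new vertex by a vertical simple random
walk step and a previously visited vertex by a horizontal one. Peres, Schapira and
Sousi proved that it is transient. We show that the largest probability of being
at a given vertex at time $n$ is of order $n^{-3/2}$, that the range satisfies a
law of large numbers with a positive limit, and that the walk can be coupled with
a non-degenerate Brownian motion with error $O(n^{1/2-\eps})$. In particular its
rate of escape is given by the Dvoretzky--Erd\H{o}s test. The same results hold
when the two kinds of step are interchanged. The main step is a coupling which
shows that the walk forgets its past at a polynomial rate.
\newline
MSC 2020 \emph{subject classifications.} Primary 60K35; secondary 60F17.
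\end{abstract}

\section{Introduction}

This paper concerns two self-interacting random walks in $\Z^3$, both started at
the origin. A \emph{horizontal} step is uniform on $\{(\pm1,0,0),(0,\pm1,0)\}$ and
a \emph{vertical} step is uniform on $\{(0,0,\pm1)\}$. The \emph{$(1,2)$-walk}
takes a vertical step when it is at a vertex for the first time, and a horizontal
step otherwise. The \emph{$(2,1)$-walk} does the opposite. They were introduced by
Benjamini, Kozma and Schapira~\cite{BKS} as versions without drift of the excited
random walk of~\cite{BW}, and both were conjectured there to be transient.

Peres, Schapira and Sousi~\cite{PSS} proved the conjecture for the $(1,2)$-walk.
They showed that its $n$-th horizontal step lands at the origin with probability
at most $Cn^{-1}\exp(-c(\log n)^{a})$, for a small $a>0$. Peres and Qin~\cite{PQ}
recently settled the case of the $(2,1)$-walk, and showed that its expected number
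of visits to $x$ decays faster than any power of $1/\log\|x\|$. They also bounded
the range at time $n$ from below, by $cn/((\log n)^{3/2}(\log\log n)^3)$ for the
$(2,1)$-walk and by $cn/\log n$ for the $(1,2)$-walk. To our knowledge it was not
known for either walk that the range grows linearly, or equivalently that all
three coordinates are diffusive.

Variants in which the two kinds of step share a coordinate were studied by
Camarena, Panizo and Ram\'irez~\cite{CPR} and by Qin~\cite{Qin}, who proved for
three of them that the distance to the origin is $n^{1/2+o(1)}$. The analogue of
our walks in $\Z^2$ behaves differently: Angel, Holmes and Ram\'irez~\cite{AHR}
showed that its range is sublinear.

Our first result strengthens transience to the bounds that hold for simple random
walk.

\begin{theorem}\label{thm:return}
Let $W$ be the $(1,2)$-walk or the $(2,1)$-walk. There exist positive constants
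$c$ and $C$ such that for all $n\ge1$
\[
c\,n^{-3/2}\le \max_{x\in\Z^3}\bP(W_n=x)\le C\,n^{-3/2},
\]
and $\sum_{n\ge0}\bP(W_n=x)\le C/(1+\|x\|)$ for all $x\in\Z^3$.
\end{theorem}

The second result identifies the scaling limit. Let $N_n$ be the number of
horizontal steps among the first $n$ steps. The range $\#\{W_0,\dots,W_{n-1}\}$
equals $n-N_n$ for the $(1,2)$-walk and $N_n$ for the $(2,1)$-walk.

\begin{theorem}\label{thm:ip}
Let $W$ be the $(1,2)$-walk or the $(2,1)$-walk. There exist $\theta\in(0,1)$ and
positive constants $\eps$ and $C$ such that for all $n\ge1$
\begin{equation}\label{eq:lln}
\bP\big(|N_n-\theta n|>n^{1-\eps}\big)\le C\exp(-n^{\eps}).
\end{equation}
Let $\Sigma=\mathrm{diag}(\theta/2,\theta/2,1-\theta)$. Then $W$ can be coupled
with a standard Brownian motion $\BM$ in $\R^3$ so that almost surely
\[
\|W_n-\Sigma^{1/2}\BM_n\|=O(n^{1/2-\eps}).
\]
\end{theorem}

The functional central limit theorem and the law of the iterated logarithm follow
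at once. So does the exact rate at which $\|W_n\|$ tends to infinity.

\begin{corollary}\label{cor:escape}
Let $\psi$ be positive and non-increasing. For both walks, almost surely,
\[
\liminf_{n\to\infty}\frac{\|W_n\|}{\sqrt n\,\psi(n)}=
\begin{cases}\infty&\text{if }\sum_n\psi(n)/n<\infty,\\
0&\text{otherwise.}\end{cases}
\]
\end{corollary}

Here is an outline of the proofs, which treat the two walks together and do not
assume transience. We allow the walk to start with a sparse set of vertices
already marked as visited. In Section~\ref{sec:range} we show that both kinds of
step have positive frequency. A Fourier inequality shows that, as long as it uses
both kinds of step, the walk spends little time in its distant past. Conversely,
a long run of steps of one kind is very unlikely unless the walk meets a much more
distant past. We combine these two facts by an induction from large scales to
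small ones. An induction in this direction was used by Kozma~\cite{Kozma} for the
excited random walk with drift.

In Section~\ref{sec:memory} we show that the frequencies do not depend on the
initial set. We drive two walks with different initial sets by the same
randomness, and show that a typical time is preceded by a cut time common to both,
after which their increments agree. Cut times of a simple random walk component
were used by Bolthausen, Sznitman and Zeitouni~\cite{BSZ} for walks in random
environment. There the component has dimension at least five and its cut times
have positive density. Here it is planar, so its cut times are only local. We use
them to exclude intersections between comparable scales, and we use martingale
defocusing, as in~\cite{GPZ,PSS}, for distant scales. Theorem~\ref{thm:ip} is
deduced in Section~\ref{sec:ip} and Theorem~\ref{thm:return} in
Section~\ref{sec:return}.

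{\bf Notation:} The letters $c,C$ stand for positive constants, not necessarily
the same at each occurrence. They may depend on exponents that have been fixed,
but never on the initial set. We abbreviate $f\le Cg$ to $f\lesssim g$, and
$f\lesssim g\lesssim f$ to $f\asymp g$. The norm $\|\cdot\|$ is Euclidean and
$\B(x,r)$ is the corresponding closed ball. An event depending on $n$ holds
\emph{with overwhelming probability} (w.o.p.) if it fails with probability at most
$C\exp(-n^c)$.

\section{Linear growth of the range}\label{sec:range}

For a finite set $A\subset\Z^3$ put $A_t=A\cup\{W_0,\dots,W_{t-1}\}$. Time $t$ is
\emph{fresh} if $W_t\notin A_t$ and \emph{old} otherwise. Let $\bP_A$ be the law
of the walk from $0$ that uses the first-visit rule at fresh times and the other
rule at old times, so that $\bP=\bP_\emptyset$. Let $(\F_t)$ be the natural
filtration. The pair $(W_t,A_t)$ is a translation invariant Markov chain. Hence an
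estimate under $\bP_A$ can be applied at any stopping time $t$, with $A_t-W_t$ in
place of $A$. We can realise the walk as
\begin{equation}\label{eq:stack}
W_t=(U_{N_t},S_{t-N_t}),
\end{equation}
where $U$ and $S$ are independent simple random walks in $\Z^2$ and $\Z$.

A \emph{column} is a set $\{u\}\times\Z$ with $u\in\Z^2$. For the $(2,1)$-walk, a
set is called \emph{$K$-thin} if it has at most $K$ points in each column. For the
$(1,2)$-walk we require in addition that, for every integer $r\ge1$, it has at
most $Kr$ points in each horizontal $r\times r$ square. Thinness passes to subsets
and translates, and the union of a $K$-thin set and a $K'$-thin set is
$(K+K')$-thin.

\begin{proposition}\label{prop:linear}
There exists $c_0\in(0,1/2)$ such that, if $A$ is $n^{1/1000}$-thin, then w.o.p.\
under $\bP_A$
\[
c_0n\le N_n\le(1-c_0)n.
\]
\end{proposition}

\begin{remark}
The condition on squares cannot be dropped. A horizontal disc $A$ of radius $n$
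about the origin has at most one point in each column, but the $(1,2)$-walk has
$N_n=n$ under~$\bP_A$.
\end{remark}

The proof needs three lemmas. Observe first that if $t$ and $t+1$ are both fresh,
then with probability at least $1/4$ the next step returns to $W_t$. Therefore
\begin{equation}\label{eq:freshrun}
\bP_A(t,\dots,t+k-1\text{ are all fresh})\le(3/4)^{\lfloor k/3\rfloor}.
\end{equation}
This observation, and the use of planar local times in the next proof, go back
to~\cite{BKS}.

\begin{lemma}\label{lem:thin}
Fix $\eps>0$. For every $A$, w.o.p.\ under $\bP_A$ the set $A_n\setminus A$ is
$n^\eps$-thin.
\end{lemma}

\begin{proof}[\bf Proof]
Let $K=\lceil n^{\eps/6}\rceil$ and use~\eqref{eq:stack}. The following hold
w.o.p.
\begin{itemize}
\item[(a)] Up to time $n+n^2$ the walk $U$ visits no site more than $K$ times, and
$\|U_{k+j}-U_k\|\le K\sqrt j$ for all $k\le n$ and $j\le n^2$.
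\item[(b)] For all $k,j\le n$, no value occurs more than $K\sqrt j$ times among
$S_k,\dots,S_{k+j-1}$.
\item[(c)] No $K$ consecutive times in $[0,n]$ are all fresh.
\end{itemize}
Indeed, the number of visits to a given site in $j$ steps has an exponential tail
on the scale $\log j$ in $\Z^2$, and on the scale $\sqrt j$ in $\Z$. We combine
this with Hoeffding's inequality, \eqref{eq:freshrun} and a union bound over
polynomially many events.

Assume (a)--(c). For the $(2,1)$-walk each point of $A_n\setminus A$ is the start
of a horizontal step, so a column contains at most $K$ such points. For the
$(1,2)$-walk a column is entered at most $K$ times and each stay contains at most
$K$ fresh times, which gives the bound $K^2$.

It remains to consider, for the $(1,2)$-walk, a square $Q\times\{z\}$ of side $r$.
We may assume $r\le n$. Cover $\{k\le n:U_k\in Q\}$ greedily by disjoint intervals
of $r^2$ integers, each beginning with a visit to $Q$. During these intervals $U$
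stays in a square of side $3Kr$, where by (a) it spends at most $9K^3r^2$ units of
time. So there are at most $9K^3$ intervals. By (c), while $N_t$ is in one of them
and $t<n$, the walk makes at most $Kr^2$ vertical steps. By (b), at most
$K^{3/2}r$ of these start at height $z$. Each point of $A_n\setminus A$ is the
start of a vertical step, so $Q\times\{z\}$ contains at most $9K^{9/2}r$ such
points. This is at most $n^\eps r$ for large $n$.
\end{proof}

\begin{lemma}\label{lem:oldrun}
If $K\ge1$ and $B\subseteq A$ is $K$-thin, then
$\bP_A(W_0,\dots,W_{k-1}\in B)\lesssim\exp(-ck/K^2)$.
\end{lemma}

\begin{proof}[\bf Proof]
Until it leaves $B$, the $(2,1)$-walk is a simple random walk in a column. From
any starting point, such a walk is in $B$ after $j$ steps with probability at most
$CK/\sqrt j$. Until it leaves $B$, the $(1,2)$-walk is a simple random walk in a
horizontal plane. After $j$ steps such a walk lies in a given square of side
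$C\sqrt j$ with probability at least $3/4$, and is at any given site with
probability at most $C/j$. So it is in $B$ with probability at most
$1/4+CK/\sqrt j$. In both cases the bound is at most $1/2$ for some
$j\asymp K^2$, and we iterate.
\end{proof}

Call a time $t$ \emph{$k$-mixed} if $\{t,\dots,t+k-1\}$ contains both a fresh time
and an old time. The next lemma is the main estimate of this section. Its proof is
a discrete relative of the classical $L^2$ estimates for elliptic equations in
non-divergence form.

\begin{lemma}\label{lem:fourier}
Let $m\ge2$, $1\le k\le m$ and $K\ge1$, and let $B$ have at most $K$ points in
each column. Then for every $A$
\[
\sum_{t<m}\bP_A(W_t\in B,\ t\text{ is $k$-mixed})
\lesssim k^4\sqrt K\,m^{3/4}(\log m)^{3/2}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $\lambda=1-1/m$, so that $\lambda^m\ge1/4$, and set
\[
g_1(x)=\sum_{t\ge0}\lambda^t\,\bP_A(W_t=x,\ W_{t+1}-W_t\text{ is horizontal}).
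\]
Define $g_2$ in the same way with vertical steps, and $f$ in the same way with the
event that $t$ is $k$-mixed. The kind of each step is determined by the past, so
the Fourier transforms on $[-\pi,\pi]^3$ satisfy
\[
\hat g_1+\hat g_2=1+\lambda\,\frac{\cos\phi_1+\cos\phi_2}{2}\,\hat g_1
+\lambda\cos\phi_3\,\hat g_2 .
\]
Thus $a_1\hat g_1+a_2\hat g_2=1$, with real coefficients
$a_1\gtrsim m^{-1}+\phi_1^2+\phi_2^2$ and $a_2\gtrsim m^{-1}+\phi_3^2$. Since
$|v+w|^2\ge4\,\mathrm{Re}(v\bar w)$ for complex $v$ and $w$, we get
\begin{equation}\label{eq:key}
\mathrm{Re}\big(\hat g_1\overline{\hat g_2}\big)\le\frac1{4a_1a_2},
\qquad\text{while}\qquad
\int_{[-\pi,\pi]^3}\frac{d\phi}{a_1a_2}\lesssim\sqrt m\,\log m .
\end{equation}
Let $\chi$ be the indicator of $\{-k,\dots,k\}^3$. If $t$ is $k$-mixed, then a
step of each kind is taken at one of the times $t,\dots,t+k-1$, from a vertex
within distance $k$ of $W_t$. Hence $f\le4k\,(g_i*\chi)$ for both $i=1$ and $i=2$.
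Parseval's identity and~\eqref{eq:key} give
\[
\sum_xf(x)^2\le16k^2\sum_x(g_1*\chi)(x)\,(g_2*\chi)(x)
=\frac{16k^2}{(2\pi)^3}\int|\hat\chi|^2\,
\mathrm{Re}\big(\hat g_1\overline{\hat g_2}\big)\,d\phi
\lesssim k^8\sqrt m\,\log m .
\]
The set $B'=B\cap\B(0,\sqrt m\log m)$ has at most $CKm(\log m)^2$ points. By the
Azuma--Hoeffding inequality, $B\setminus B'$ contributes $O(1)$ to the sum in the
statement. The contribution of $B'$ is at most $4\sum_{x\in B'}f(x)$, and the
Cauchy--Schwarz inequality gives the result.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:linear}]
We first bound the expectation, assuming only that $A$ is $n^{1/400}$-thin. Put
$A_t=\emptyset$ for $t<0$. For an integer $m\ge2$ let $k=\lceil m^{1/30}\rceil$,
$K=m^{1/90}$ and
\[
p(m)=\frac1n\sum_{t=0}^{n-1}\bP_A(W_t\in A_{t-m}),\qquad
q(m)=\frac1n\sum_{t=0}^{n-1}\bP_A(t\text{ is not $k$-mixed}).
\]
Note that $p(m)=0$ for $m\ge n$.

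\begin{claim}\label{cl:recursion}
For $2\le m<n$, with $C$ independent of $m$ and $n$,
\[
q(m)\le k\,p(m^2)+Cm^{-1/10}\qquad\text{and}\qquad
p(m)\le p(m^2)+q(m)+Cm^{-1/10}.
\]
\end{claim}

\begin{proof}[\bf Proof]
Let $B_t=A_t\setminus A_{t-m^2}$. If $m\le n^{1/4}$, we discard the times $t<m^2$,
at a cost of $m^2/n\le m^{-2}$ in each average. For every remaining $t$,
\begin{equation}\label{eq:Bt}
\bP_A(B_t\text{ is not $K$-thin})\lesssim\exp(-m^c).
\end{equation}
For $t\ge m^2$ this is Lemma~\ref{lem:thin} applied at time $t-m^2$. Otherwise
$m>n^{1/4}$, so $A$ is $m^{1/100}$-thin, and we apply the lemma at time $0$.

We now bound $q(m)$. The times $t>n-k$ contribute at most $k/m$. Suppose that
$t\le n-k$ is not $k$-mixed. Then either $t,\dots,t+k-1$ are all fresh, or
$W_s\in A_{s-m^2}$ for one of these times $s$, or $W_t,\dots,W_{t+k-1}$ all lie in
$B_t$. The second case contributes at most $k\,p(m^2)$. The other two have
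probability at most $C\exp(-m^c)$, by \eqref{eq:freshrun}, \eqref{eq:Bt} and
Lemma~\ref{lem:oldrun}, because $k/K^2\ge m^{1/90}$.

To bound $p(m)$, cover the remaining times by at most $2n/m$ blocks $[s,s+m)$,
where $s$ is a remaining time divisible by $m$. If $t\in[s,s+m)$ and
$W_t\in A_{t-m}\setminus A_{t-m^2}$, then $W_t\in B_s$. By~\eqref{eq:Bt} and
Lemma~\ref{lem:fourier} applied at time $s$, the expected number of $k$-mixed
times $t$ in the block with $W_t\in B_s$ is at most
$Cm^{8/9}(\log m)^{3/2}\lesssim m^{9/10}$. All other times with $W_t\in A_{t-m}$
are counted by $p(m^2)$ or by $q(m)$.
\end{proof}

By the claim, there is $C_1$ such that, for $2\le m<n$, the bound
$p(m^2)\le m^{-1/10}$ implies $\max(p(m),q(m))\le C_1m^{-1/15}$. Choose $m_0$,
independent of $n$, so that $C_1m^{-1/15}\le m^{-1/20}\le1/2$ for all $m\ge m_0$.
Downward induction on $m$ gives $p(m)\le m^{-1/20}$ for all $m\ge m_0$, and then
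$q(m_0)\le1/2$ if $n>m_0$. Let $k_0=\lceil m_0^{1/30}\rceil$. The expected number
of $k_0$-mixed times $t\le n-k_0$ is at least $n/2-k_0$, and each time lies in at
most $k_0$ of the intervals $[t,t+k_0)$. With $c_0=1/(8k_0)$ we obtain, for large
$n$,
\begin{equation}\label{eq:meanlinear}
2c_0n\le\bE_A[N_n]\le(1-2c_0)n\qquad\text{whenever $A$ is $n^{1/400}$-thin.}
\end{equation}

Finally let $m=\lfloor\sqrt n\rfloor$. For every $A$, the Azuma--Hoeffding
inequality shows that w.o.p.
\begin{equation}\label{eq:azuma}
\Big|N_n-\sum_{j=0}^{\lfloor n/m\rfloor-1}
\bE_A\big[N_{(j+1)m}-N_{jm}\,\big|\,\F_{jm}\big]\Big|\le n^{4/5}.
\end{equation}
If $A$ is $n^{1/1000}$-thin, then by Lemma~\ref{lem:thin} the set $A_n$ is
$m^{1/400}$-thin w.o.p. On that event \eqref{eq:meanlinear}, with $m$ in place of
$n$, applies to every term of the sum, and the proposition follows.
\end{proof}

\section{Loss of memory}\label{sec:memory}

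The goal of this section is to show that a thin initial set has little effect on
the number of horizontal steps.

\begin{proposition}\label{prop:memory}
There exists $\delta\in(0,1/2)$ such that for all $n\ge1$ and all $n^\delta$-thin
sets $A$
\[
\big|\bE_A[N_n]-\bE[N_n]\big|\lesssim n^{1-\delta}.
\]
\end{proposition}

Following~\cite{PSS}, we use the horizontal steps as a clock. Let
$\tau_k=\min\{t:N_t=k\}$. Since $A$ is finite, both kinds of step occur infinitely
often almost surely. \emph{Stage $k$} consists of the times
$\tau_k\le t<\tau_{k+1}$. It is spent in the column over $U_k$ and contains
$D_k=\tau_{k+1}-\tau_k-1$ vertical steps. Let $M_k$ be the third coordinate of
$W_{\tau_k}$, and let $\RR(J)$ be the set of vertices visited during the stages
$k\in J$.

In this section we build the walk from $U$ and an independent array $(\xi_{k,i})$
of independent fair signs, using $\xi_{k,i}$ for the $i$-th vertical step of stage
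$k$. Set
\[
\GG_k=\sigma\big(U_0,\dots,U_k,\ (\xi_{j,i})_{j<k,\,i\ge1}\big),\qquad
\HH_k=\GG_k\vee\sigma(U).
\]
The path up to time $\tau_k$ is $\GG_k$-measurable. Given $\HH_k$, the successive
vertical steps made from stage $k$ onwards are independent fair signs, since each
one reads an unused entry of the array. The same holds at stopping times of
$(\HH_k)$.

Let $\Lambda=1/c_0$ and let $b\ge1$ be an integer. Define $\Gamma_k\in\GG_k$ to be
the event that $D_i\le\Lambda b$ for all $i<k$ and
\[
(j-i)/\Lambda\le D_i+\dots+D_{j-1}\le\Lambda(j-i)
\qquad\text{for all $0\le i<j\le k$ with $j-i\ge b$.}
\]
These events decrease with $k$.

\begin{lemma}\label{lem:clock}
Fix $\eps\in(0,1)$ and let $b=\lceil n^\eps\rceil$. If $A$ is
$n^{\eps/2000}$-thin, then $\Gamma_n$ holds w.o.p.
\end{lemma}

\begin{proof}[\bf Proof]
By Lemma~\ref{lem:thin}, the set $A_{n^2}$ is $b^{1/1000}$-thin w.o.p.
Proposition~\ref{prop:linear} and a union bound then show that w.o.p.\ in every
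time interval of length at least $b$ inside $[0,n^2]$, the proportion of
horizontal steps lies in $[c_0,1-c_0]$. For large $n$ this forces $\tau_n\le n^2$,
and we apply it to the intervals $[\tau_i,\tau_j]$. The bound on a single $D_i$
follows from the case $j-i=b$.
\end{proof}

The next lemma is proved by the method of nested space-time rectangles
of~\cite{GPZ,PSS}. It gives a polynomial bound because $\Lambda$ is a constant. In
this lemma and its corollary, the constants and exponents depend only on
$\Lambda$, and in particular not on $b$.

\begin{lemma}\label{lem:defocus}
There exists $\alpha\in(0,1)$ such that for all $s<t$, $r\ge4\Lambda b$ and
$z\in\Z$, almost surely
\[
\bP_A\big(|M_t-z|\le r,\ \Gamma_t\,\big|\,\HH_s\big)
\lesssim\Big(\frac{r^2}{t-s}\Big)^{\alpha}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
For integers $i$ with $r\le2^i\le\sqrt{t-s}$ let
\[
\sigma_i=\inf\{k\in[t-4^i,t]:|M_k-z|\le2^i\},\qquad
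E_i=\{\sigma_i<\infty\}\cap\Gamma_{\sigma_i}.
\]
Then $\sigma_i\le\sigma_{i-1}$ and $E_{i-1}\subseteq E_i\in\HH_{\sigma_i}$, and
the event in the statement is contained in every $E_i$. So it is enough to show
that $\bP_A(E_{i-1}\mid\HH_{\sigma_i})\le1-c$ on $E_i$, whenever both $i$ and
$i-1$ are in the above range.

Let $S'_j$ be the height after $j$ vertical steps counted from the start of stage
$\sigma_i$. Given $\HH_{\sigma_i}$, this is a simple random walk. On $E_{i-1}$ we
have $|S'_j-z|\le2^{i-1}$ for $j=\sum_{\sigma_i\le k<\sigma_{i-1}}D_k$. Moreover
$j\le\Lambda4^i$, because $\Gamma_{\sigma_{i-1}}$ holds and
$b\le 4^{i-1}\le\sigma_{i-1}-(t-4^i)\le4^i$.

If $\sigma_i=t-4^i$, then for the same reason $j\ge4^{i-1}/\Lambda$. From any
starting point, with probability at least $c$, the walk $S'$ is at distance more
than $2^{i-1}$ from $z$ throughout $[4^{i-1}/\Lambda,\Lambda4^i]$. If
$\sigma_i>t-4^i$, then $|M_{\sigma_i-1}-z|>2^i$, so on $E_i$ we have
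$|S'_0-z|>2^i-\Lambda b\ge\frac342^i$. With probability at least $c$, the walk
$S'$ stays within distance $2^{i-2}$ of $S'_0$ for $\Lambda4^i$ steps. In both
cases $E_{i-1}$ then fails.
\end{proof}

\begin{corollary}\label{cor:intersect}
Let $\beta=\alpha/2$. If $\ell\ge(4\Lambda b)^2$ and $t\ge s+\ell$, then almost
surely
\[
\bP_A\big(\RR([s,s+\ell))\cap\RR([t,t+\ell))\ne\emptyset,\ \Gamma_{t+\ell}
\,\big|\,\GG_s\big)\lesssim\Big(\frac{\ell}{t-s}\Big)^{1+\beta}.
\]
\end{corollary}

\begin{proof}[\bf Proof]
Put $L=(t-s)/\ell$ and $r=\sqrt\ell\,L^{\alpha/8}$. On $\Gamma_{t+\ell}$ each of
the two groups of stages lasts at most $(1+\Lambda)\ell$ steps. By the maximal
Azuma--Hoeffding inequality, the probability that $W$ moves further than $r$ in
this many steps after $\tau_s$, or after $\tau_t$, is at most
$C\exp(-cL^{\alpha/4})$. If it does not, an intersection requires
$\|U_t-U_s\|\le2r$ and $|M_t-M_s|\le2r$. The first of these events belongs to
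$\HH_s$ and has probability at most $Cr^2/(t-s)$ given $\GG_s$. Applying
Lemma~\ref{lem:defocus} to the second, we get the bound
$CL^{-(1-\alpha/4)(1+\alpha)}\le CL^{-1-\beta}$.
\end{proof}

We also need a fact about planar simple random walk, whose proof is postponed to
the end of the section. We write $U[a,a']=\{U_k:a\le k\le a'\}$, and similarly for
half-open intervals.

\begin{proposition}\label{prop:cut}
There exists $c>0$ such that for every sufficiently large power of two $\ell$ and
every integer $h\ge1$
\[
\bP\big(\exists\,m\in[\ell,2\ell):\
U[0,m]\cap U(m,2^{h+1}\ell]=\emptyset\big)\ge c/h.
\]
\end{proposition}

\begin{proof}[\bf Proof of Proposition~\ref{prop:memory}]
We may assume that $n$ is large. Let $\gamma=\alpha/20$, let
$\eps\in(0,\gamma/4]$ be a constant to be chosen at the end, and let
$b=\lceil n^\eps\rceil$. Suppose that $A$ is $n^{\eps/2000}$-thin. Using the same
$U$ and $(\xi_{k,i})$, construct $W$ with initial set $A$ and $W'$ with empty
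initial set. Primes will refer to $W'$, and
$\overline\Gamma_k=\Gamma_k\cap\Gamma'_k$. We will show that for some
$\kappa\in(0,1/2)$ that does not depend on $\eps$,
\begin{equation}\label{eq:agree}
\bP\big(D_u\ne D'_u,\ \overline\Gamma_n\big)\lesssim n^{-\kappa}
\qquad\text{for all }\sqrt n\le u<n .
\end{equation}

Fix such a $u$ and let $j_0=\lfloor\gamma\log_2n\rfloor$. The integers
$j\in[j_0,\log_2u]$ will be called \emph{scales}. Partition the stages
$0,\dots,u$ into the intervals
\[
J_{j_0}=\{k:0\le u-k<2^{j_0+1}\},\qquad
J_j=\{k\ge0:2^j\le u-k<2^{j+1}\}\quad(j>j_0).
\]
Larger scales thus correspond to earlier stages. Let $h\ge2$ be an integer. A
\emph{link} is an interval of scales $e=[i,j]$ with $j-i\ge h$, and $|e|=j-i+1$.
The link is \emph{open} if $\overline\Gamma_{1+\max J_i}$ holds and at least one
of the sets $\RR(J_i)\cap\RR(J_j)$ and $\RR'(J_i)\cap\RR'(J_j)$ is non-empty. A
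scale $j\in[j_0+3h,2j_0]$ is \emph{separating} if there is $s\in J_j$ such that
\begin{equation}\label{eq:separating}
U_k\ne U_{k'}\quad\text{for all }k,k'\in J_{j-h}\cup\dots\cup J_{j+h}
\text{ with }k<s\le k'.
\end{equation}

\begin{claim}\label{cl:scale}
There exist $h$ and $\kappa>0$, not depending on $\eps$, such that with
probability at least $1-Cn^{-\kappa}$ some separating scale belongs to no open
link.
\end{claim}

\begin{proof}[\bf Proof]
By Proposition~\ref{prop:cut}, applied to the reversed walk $(U_{u-m}-U_u)_m$ with
$\ell=2^j$, each $j\in[j_0+3h,2j_0]$ is separating with probability at least
$c/h$. For $j=j_0+3h,\,j_0+6h,\dots$ these events involve disjoint sets of
increments of $U$, so they are independent. By Chernoff's bound, there is $c_1>0$,
independent of $h$, such that there are at least $c_1h^{-2}\log n$ separating
scales, except with probability at most $Cn^{-c/h^2}$.

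Next consider a link $e=[i,j]$ and let $\ell=\#J_i\in\{2^i,2^{i+1}\}$. Since
$\eps\le\gamma/4$, we have $\ell\ge(4\Lambda b)^2$. Cover $J_j$ by at most
$2^{j-i}$ intervals $[s,s+\ell)$ with $s\in J_j$. Each of them satisfies
$\min J_i-s\ge2^{j-1}\ge\ell$, so Corollary~\ref{cor:intersect} gives
\[
\bP\big(e\text{ is open}\,\big|\,\GG_{\min J_j}\big)\le C_22^{-\beta|e|}.
\]
The event that $e$ is open belongs to $\GG_{1+\max J_i}$. By successive
conditioning, the links of a pairwise disjoint family $\mathcal E$ are therefore
all open with probability at most $\prod_{e\in\mathcal E}C_22^{-\beta|e|}$.

Let $X$ be the number of scales that belong to an open link. Take a minimal family
of open links covering these scales, and order it from left to right. The links in
odd positions are pairwise disjoint, and so are those in even positions. Hence
some disjoint family of open links has total size at least $X/2$. Summing over all
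disjoint families, we get
\[
\bE\big[2^{\beta X/4}\big]\le\prod_{e}\big(1+C_22^{-\beta|e|/2}\big)
\le\exp\big(C2^{-\beta h/2}\log n\big).
\]
Markov's inequality now gives
\[
\bP\big(X\ge c_1h^{-2}\log n\big)
\le\exp\big((C2^{-\beta h/2}-ch^{-2})\log n\big),
\]
with $c$ and $C$ independent of $h$. We fix $h$ large enough to make the exponent
negative. Outside the two exceptional events, there are more than $X$ separating
scales.
\end{proof}

We next check that $W$ is unlikely to meet $A$ shortly before stage $u$. On
$\Gamma_n$, a stage $k<n$ can meet $A$ only if $M_k$ is within $\Lambda b$ of one
of at most $n^\eps$ heights, and these heights are determined by $U_k$. So
Lemma~\ref{lem:defocus} with $s=0$ gives
\begin{equation}\label{eq:avoidA}
\bP\big(\RR([u-2n^{2\gamma},u])\cap A\ne\emptyset,\ \Gamma_n\big)
\lesssim n^{2\gamma+\eps}\big(b^2/\sqrt n\big)^{\alpha}\lesssim n^{-\gamma}.
\end{equation}

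Suppose now that $\overline\Gamma_n$ holds, that the event in~\eqref{eq:avoidA}
does not, and that $j$ is a separating scale in no open link. Let $s\in J_j$ be as
in~\eqref{eq:separating}, and note that $u-s<2n^{2\gamma}$. Let $k<s\le k'\le u$,
say $k'\in J_i$ and $k\in J_{i'}$, so that $i\le j\le i'$. If $i'-i<h$, then
stages $k$ and $k'$ take place in different columns, by~\eqref{eq:separating}. If
$i'-i\ge h$, then $[i,i']$ is a link containing $j$, so it is not open. In both
cases, and for both walks, the two stages have no vertex in common. Thus
\[
\RR([s,u])\cap A_{\tau_s}=\emptyset\qquad\text{and}\qquad
\RR'([s,u])\cap A'_{\tau'_s}=\emptyset .
\]
For either walk, a time in the stages $s,\dots,u$ is therefore old exactly when
the current vertex has already been visited since the start of stage $s$. The two
walks read the same variables from that stage on. By induction on the number of
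steps, their increments agree throughout these stages, and in particular
$D_u=D'_u$. This proves~\eqref{eq:agree}, after decreasing $\kappa$ if necessary.

Let $\Delta=\sum_{u<n}|D_u-D'_u|$. The integer sequences $(\tau_k)$ and
$(\tau'_k)$ are strictly increasing and differ by at most $\Delta$ for $k\le n$.
As $N_n=\max\{k:\tau_k\le n\}$, it follows that $|N_n-N'_n|\le\Delta$. On
$\overline\Gamma_n$ each term of $\Delta$ is at most $\Lambda b$. By
\eqref{eq:agree} and Lemma~\ref{lem:clock},
\[
\bE|N_n-N'_n|\lesssim b\,(\sqrt n+n^{1-\kappa})+n\,\bP\big(\overline\Gamma_n^{\,c}\big)
\lesssim n^{1-\kappa+\eps}.
\]
We conclude by taking $\eps=\min(\gamma/4,\kappa/2)$ and $\delta=\eps/2000$.
\end{proof}

It remains to prove Proposition~\ref{prop:cut}. Let $U^1,U^2$ be independent
simple random walks in $\Z^2$ started at $0$, and let
$E_n=\{U^1[0,n]\cap U^2(0,n]=\emptyset\}$. Lawler~\cite{Lawler} proved that
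$\bP(E_n)$ is comparable to a power of $n$, and Lawler, Schramm and
Werner~\cite{LSW} determined the exponent:
\begin{equation}\label{eq:lawler}
\bP(E_n)\asymp n^{-5/8}.
\end{equation}
As in~\cite{Lawler} we use the second moment method. We derive the necessary
moment bounds from~\eqref{eq:lawler}.

\begin{proof}[\bf Proof of Proposition~\ref{prop:cut}]
Let $T_n$ be the number of $m<n$ with $U[0,m]\cap U(m,n]=\emptyset$. By
\eqref{eq:lawler}, $\bE[T_n]\lesssim n^{3/8}$. Splitting the path into $q$ pieces
shows that $T_{qn}$ is at most a sum of $q$ independent copies of $T_n$. We expand
the cube and use $\bE[T_n^2]^2\le\bE[T_n]\,\bE[T_n^3]$ to get
\[
\bE[T_{qn}^3]\le q\,\bE[T_n^3]+3q^2\,\bE[T_n^2]\,\bE[T_n]+q^3\,\bE[T_n]^3
\le3q\,\bE[T_n^3]+3q^3\,\bE[T_n]^3 .
\]
So $a_n=n^{-9/8}\bE[T_n^3]$ satisfies $a_{qn}\le3q^{-1/8}a_n+Cq^3$. Taking
$q=2^{24}$ shows that $a_n$ is bounded along powers of two. In particular
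\begin{equation}\label{eq:second}
\bE[T_{2\ell}^2]\lesssim\ell^{3/4}.
\end{equation}

Let $n=d\ell$ and $r=\eta\sqrt n$, where the even integer $d$ and $\eta>0$ are
constants to be chosen, and $\ell$ is large enough that $r\ge1$. By the Markov
property at time $n/2$,
\[
\bP(E_n,\ \|U^2_n\|<5r)\le\bP(E_{n/2})\,\sup_x\bP(\|x+U_{n/2}\|<5r)
\lesssim\eta^2n^{-5/8}.
\]
Let $U^*=\max_{k\le2\ell}\|U^1_k\|$ and
$O_i=\max_{2^i\le k\le2^{i+1}}\|U^1_k-U^1_{2^i}\|$. Then
$U^*\le1+\sum_{1\le2^i\le\ell}O_i$, and $O_i$ is independent of
$E_{2^i}\supseteq E_n$. Minkowski's inequality gives
\[
\bE\big[(U^*)^2\,\ind(E_n)\big]^{1/2}
\lesssim1+\sum_{1\le2^i\le\ell}2^{i/2}\,2^{-5i/16}\lesssim\ell^{3/16},
\]
and hence $\bP(E_n,\ U^*>r)\lesssim\eta^{-2}d^{-3/8}n^{-5/8}$. Fixing $\eta$ small
and then $d$ large, we obtain from~\eqref{eq:lawler} that
\begin{equation}\label{eq:apart}
\bP\big(E_n,\ U^*\le r,\ \|U^2_n\|\ge5r\big)\gtrsim\ell^{-5/8}.
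\end{equation}

For $m\in[\ell,2\ell)$ let
\[
G_m=\big\{U[0,m]\cap U(m,m+n]=\emptyset,\ \ U[0,m]\subseteq\B(0,2r),\ \
\|U_{m+n}\|\ge4r\big\}.
\]
Applying~\eqref{eq:apart} to the path seen backwards and forwards from $U_m$ gives
$\bP(G_m)\gtrsim\ell^{-5/8}$. At most $T_{2\ell}$ of the events $G_m$ occur. By
\eqref{eq:second} and the Cauchy--Schwarz inequality, at least one occurs with
probability bounded away from $0$. If $m$ is the smallest index for which $G_m$
occurs, then $m+n$ is a stopping time. From a point of norm at least $4r$, the walk
reaches distance $C2^hr$ from the origin before hitting $\B(0,2r)$ with
probability at least $c/h$; see~\cite[Chapter~6]{LL}. Since $r\asymp\sqrt\ell$,
for large $C$ it then avoids $\B(0,2r)$ for another $2^{h+1}\ell$ steps with
probability at least $1/2$, by Doob's inequality. When all this happens,
$U[0,m]\cap U(m,2^{h+1}\ell]=\emptyset$.
\end{proof}

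\section{Proof of the invariance principle}\label{sec:ip}

From now on $\delta$ is the constant of Proposition~\ref{prop:memory}. We begin by
constructing $\theta$.

\begin{lemma}\label{lem:theta}
There exists $\theta\in(0,1)$ such that
$|\bE_A[N_n]-\theta n|\lesssim n^{1-\delta}$ for all $n\ge1$ and all
$n^\delta$-thin sets $A$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $\theta_n=\bE[N_n]/n$. Suppose that $m\ge2$ and $m^2\le n\le m^4$. By
Lemma~\ref{lem:thin}, under $\bP$ the set $A_n$ is $m^\delta$-thin except with
probability $C\exp(-m^c)$. Applying Proposition~\ref{prop:memory} at the times
$0,m,2m,\dots$, we get
\[
|\theta_n-\theta_m|\lesssim m^{-\delta}+\exp(-m^c)+m/n\lesssim m^{-\delta}.
\]
For arbitrary $n\ge m^2$, we use this along the sequence $m,m^2,m^4,\dots$ and
obtain $|\theta_n-\theta_m|\lesssim\sum_{j\ge0}m^{-2^j\delta}\lesssim m^{-\delta}$.
So $\theta_n$ has a limit $\theta$, and $|\theta_m-\theta|\lesssim m^{-\delta}$.
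By~\eqref{eq:meanlinear} we have $0<\theta<1$. One more application of
Proposition~\ref{prop:memory} gives the statement for general $A$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:ip}]
Let $m=\lfloor\sqrt n\rfloor$. The set $A_n$ is $m^\delta$-thin w.o.p., and then
Lemma~\ref{lem:theta} applies to each term of the sum in~\eqref{eq:azuma}. Thus
w.o.p.\ $|N_n-\theta n|\le n^{4/5}+Cn^{1-\delta/2}$, which proves~\eqref{eq:lln}
with some exponent $\eps_0>0$. By the Borel--Cantelli lemma,
$N_n=\theta n+O(n^{1-\eps_0})$ almost surely.

We now use~\eqref{eq:stack}. The sum and the difference of the two coordinates of
$U$, together with $S$, are three independent simple random walks on $\Z$.
By~\cite{KMT}, each can be coupled with a Brownian motion with error $O(\log k)$ at
time $k$, almost surely. This gives independent standard Brownian motions $\BM'$
in $\R^2$ and $\BM''$ in $\R$ with
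\[
W_n=\big(\BM'_{N_n/2},\,\BM''_{n-N_n}\big)+O(\log n).
\]
Almost surely, the oscillations of a Brownian motion over subintervals of $[0,n]$
of length $O(n^{1-\eps_0})$ are uniformly $O(n^{(1-\eps_0)/2}\log n)$. At this cost
we can replace $N_n$ by $\theta n$. The process
$(\BM'_{\theta t/2},\BM''_{(1-\theta)t})$ equals $\Sigma^{1/2}\BM_t$ for a standard
Brownian motion $\BM$, so the theorem holds with $\eps=\eps_0/3$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:escape}]
The test of Dvoretzky and Erd\H{o}s~\cite{DE} says that in $\R^3$, for positive
non-increasing $\psi$, the quantity $\liminf_{t\to\infty}\|\BM_t\|/(\sqrt t\,\psi(t))$
is almost surely infinite if $\int^\infty\psi(t)\,dt/t<\infty$, and almost surely
zero otherwise. In particular $\|\BM_t\|\ge t^{(1-\eps)/2}$ for all large $t$. In
the coupling of Theorem~\ref{thm:ip} we therefore have
$\|W_{\lfloor t\rfloor}\|\asymp\|\BM_t\|$ for all large $t$. It remains to apply the
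test to $\psi(\lfloor t\rfloor)$.
\end{proof}

\section{Proof of the return probability bound}\label{sec:return}

An invariance principle does not control the probability of a single vertex $x$.
For this we use Lemma~\ref{lem:theta} at every distance from $x$, down to a
constant. For a power of two $r$ let
\[
F_t(r)=\big\{A_t\cap\B(x,r')\text{ is $(r')^{\delta/2}$-thin for every power of two }
r'\ge r\big\}.
\]
This event belongs to $\F_t$ and decreases with $t$. We first prove the bound on
$F_n(r)$, by means of a supersolution of the heat equation. Comparison arguments
of this kind were used for controlled martingales in~\cite{AZ}. In~\cite{Qin} a
time-independent test function is followed in a similar way, until the past stops
being sparse.

\begin{lemma}\label{lem:super}
There exist a power of two $r_0$ and a constant $C_0$ such that for all powers of
two $r\ge r_0$ and all $A$, $x$ and $n\ge0$
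\[
\bP_A\big(W_n\in\B(x,r),\ F_n(r)\big)\le C_0\,r^3\,(1+n+\|x\|^2)^{-3/2}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
For $s\ge1$ and $y\in\R^3$ write $\rho=(s+\|y\|^2)^{1/2}$. Let $\gamma=\delta/4$,
let $\eta\in(0,1)$, and define
\[
\Phi(s,y)=(1-s^{-\gamma})\,s^{-3/2}e^{-\|y\|^2/(2s)}+\eta\,s\,\rho^{-5-2\gamma},
\qquad\LL=-\partial_s+\tfrac12\Delta_y .
\]
Then $\Phi\ge0$ and $|\partial_s^i\nabla_y^j\Phi|\lesssim\rho^{-3-2i-j}$ for
$0\le i,j\le3$. The Gaussian kernel is annihilated by $\LL$, so for some constant
$C_1$
\[
\LL\Phi\le-\gamma\,s^{-5/2-\gamma}e^{-\|y\|^2/(2s)}
-\eta\,\rho^{-5-2\gamma}\big(1-C_1s/\rho^2\big).
\]
If $\rho^2\ge2C_1s$, the second term is at most $-\eta\rho^{-5-2\gamma}/2$.
Otherwise the first term is at most $-\gamma e^{-C_1}\rho^{-5-2\gamma}$ and the
second is at most $\eta C_1\rho^{-5-2\gamma}$. So we can fix $\eta$ small enough
that everywhere
\begin{equation}\label{eq:strict}
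\LL\Phi\le-c\,\rho^{-5-\delta/2}.
\end{equation}

For $t\le n$ put
\[
s_t=n-t+r^2,\qquad y_t=\Sigma^{-1/2}(W_t-x),\qquad
\rho_t=(s_t+\|y_t\|^2)^{1/2},\qquad
\ell_t=\Big\lfloor\frac{\rho_t}{4\|\Sigma^{-1/2}\|}\Big\rfloor .
\]
Note that $\rho_t\ge r$, that $\|W_t-x\|\le\rho_t$, and that
$1\le\ell_t\le\rho_t/4$ if $r_0$ is large. Suppose that $F_t(r)$ holds and that
$t+\ell_t\le n$, and write $\ell=\ell_t$ and $\rho=\rho_t$. The next $\ell$ steps
depend on $A_t$ only through $A_t\cap\B(x,2\rho)$. This set is
$(4\rho)^{\delta/2}$-thin, and hence $\ell^\delta$-thin if $r_0$ is large.

Under any $\bP_A$, the vector $W_\ell$ has mean zero and a diagonal covariance
matrix, with entries $\bE_A[N_\ell]/2$, $\bE_A[N_\ell]/2$ and $\ell-\bE_A[N_\ell]$.
So by Lemma~\ref{lem:theta}, given $\F_t$, the increment $y_{t+\ell}-y_t$ has mean
zero and covariance $\ell I+O(\ell^{1-\delta})$. Its third absolute moment is
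$O(\ell^{3/2})$, by the Azuma--Hoeffding inequality. Its norm is at most $\rho/4$,
so $(s+\|y\|^2)^{1/2}\ge\rho/2$ for $s\in[s_{t+\ell},s_t]$ and $y$ on the segment
from $y_t$ to $y_{t+\ell}$. Taylor's formula gives
\[
\bE_A\big[\Phi(s_{t+\ell},y_{t+\ell})\,\big|\,\F_t\big]-\Phi(s_t,y_t)
=\ell\,\LL\Phi(s_t,y_t)
+O\big(\ell^{1-\delta}\rho^{-5}+\ell^{3/2}\rho^{-6}+\ell^2\rho^{-7}\big).
\]
As $\ell\asymp\rho$ and $\delta<1/2$, the error is $O(\ell\rho^{-5-\delta})$. By
\eqref{eq:strict}, the right hand side is negative if $r_0$ is large.

Let $t_0=0$ and $t_{i+1}=t_i+\ell_{t_i}$. Let $T\le n$ be the first $t_i$ such that
$F_{t_i}(r)$ fails or $t_i+\ell_{t_i}>n$. By optional stopping,
\[
\bE_A[\Phi(s_T,y_T)]\le\Phi(s_0,y_0)\lesssim(1+n+\|x\|^2)^{-3/2}.
\]
On the event in the statement $F_T(r)$ holds, so $n-T<\ell_T$. Then
$s_T\le r^2+\rho_T$ and $\|y_T\|\le Cr+\rho_T/4$, which together force
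$\rho_T\lesssim r$. Since $s_T\ge r^2$, it follows that
$\Phi(s_T,y_T)\gtrsim r^{-3}$ on this event. Markov's inequality completes the
proof.
\end{proof}

To remove the event $F_n(r)$, we show that a thick set near $x$ is very unlikely
unless the walk returns there many times, and that each return has a cost.

\begin{proof}[\bf Proof of Theorem~\ref{thm:return}]
Since $\bE\|W_n\|^2=n$, we have $\bP(\|W_n\|\le2\sqrt n)\ge3/4$, and this gives the
lower bound.

For the upper bounds we may assume that $r_0\ge4C_0$. Let $r_n^*$ be the smallest
power of two $r\ge r_0$ for which $F_n(r)$ holds; it exists because $A_n$ is
finite. By Lemma~\ref{lem:super}, the probabilities $\bP(W_n=x,\ r^*_n=r_0)$
satisfy both of the required bounds.

Fix a power of two $r>r_0$ and put $L=r^8$. Let $\sigma_1$ be the first time at
which the walk is in $\B(x,r)$, and let $\sigma_{i+1}$ be the first such time that
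is at least $\sigma_i+L$. Call $i$ \emph{heavy} if
$A_{\sigma_i+L}\setminus A_{\sigma_i}$ is not $r^{\delta/4}$-thin. By
Lemma~\ref{lem:thin}, given $\F_{\sigma_i}$ this has probability at most
$p_r=C\exp(-r^c)$. Set
\[
f_0(t)=\bP(\sigma_1=t,\ F_t(r)),\qquad f(t)=C_0r^3(1+t)^{-3/2}\,\ind(t\ge L).
\]
Lemma~\ref{lem:super} gives $f_0(t)\le C_0r^3(1+t+\|x\|^2)^{-3/2}$. Applied at the
times $\sigma_i$ and $\sigma_i+L$ respectively, it also gives, on
$\{\sigma_i<\infty\}$,
\begin{equation}\label{eq:kernel}
\begin{split}
\bP\big(\sigma_{i+1}=\sigma_i+t,\ F_{\sigma_i+t}(r)\,\big|\,\F_{\sigma_i}\big)
&\le f(t),\\
\bP\big(i\text{ is heavy},\ \sigma_{i+1}=\sigma_i+t,\ F_{\sigma_i+t}(r)
\,\big|\,\F_{\sigma_i}\big)&\le p_r(2L)^{3/2}f(t).
\end{split}
\end{equation}
In the second line we used that $1+t\le2L(1+t-L)$ for $t\ge L$.

Suppose that $W_n=x$ and $r_n^*=r$, and let $m$ be the last index with
$\sigma_m\le n$. Then $\sigma_m>n-L$, and $F_{\sigma_i}(r)$ holds for all
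$i\le m$. The set $A_n\cap\B(x,r/2)$ is not $(r/2)^{\delta/2}$-thin, and it is
covered by the sets $A_{\sigma_i+L}\setminus A_{\sigma_i}$ with $i\le m$. So either
$m\ge r^{\delta/4}/2$ or some $i\le m$ is heavy. Let $g_m$ be the convolution of
$f_0$ with $m-1$ copies of $f$. We sum over the values of
$\sigma_1,\dots,\sigma_m$ and use~\eqref{eq:kernel}, together with the bound $p_r$
when the heavy index is $m$. This yields
\begin{equation}\label{eq:renewal}
\bP(W_n=x,\ r_n^*=r)\le\sum_{m\ge1}w_m\sum_{n-L<t\le n}g_m(t),\qquad
w_m=\ind\big(m\ge r^{\delta/4}/2\big)+m\,p_r(2L)^{3/2}.
\end{equation}

We have $\sum_tf(t)\le2C_0/r\le1/2$ and
$\sum_tf_0(t)\le\min\{1,\,Cr^3/(1+\|x\|)\}$. If $m$ non-negative integers add up
to $t$, then one of them is at least $t/m$. Therefore
\[
g_m(t)\lesssim r^3m^{5/2}2^{-m}(1+t)^{-3/2}\qquad\text{and}\qquad
\sum_tg_m(t)\lesssim\frac{r^32^{-m}}{1+\|x\|}.
\]
Moreover $\sum_mw_m\,m^{5/2}2^{-m}\lesssim\exp(-r^c)$, and $n\le L(1+t)$ whenever
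$t\ge0$ and $t>n-L$. Substituting in~\eqref{eq:renewal}, we find
\begin{align*}
\bP(W_n=x,\ r_n^*=r)&\lesssim r^3L^{5/2}\exp(-r^c)\,n^{-3/2},\\
\sum_{n\ge0}\bP(W_n=x,\ r_n^*=r)&\lesssim r^3L\exp(-r^c)\,(1+\|x\|)^{-1}.
\end{align*}
Both bounds are summable over $r$, and the theorem is proved.
\end{proof}

\end{document}
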